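\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\ddd{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}
\title[Fourier extension on rough convex surfaces]{On Fourier extension estimates and their $L^p$ extremals for rough convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Stein--Tomas inequality with affine surface measure, in every dimension, for the graph of any convex function whose Monge--Amp\`ere measure is comparable to a power of a polynomial. No smoothness is assumed, the curvature may vanish, and the constant is uniform. We also show that the Stein--Tomas theorem holds for every closed convex hypersurface whose Gaussian curvature lies between two positive constants, however rough it is. As an application, $L^p$ extremals exist on rough homogeneous surfaces for all $p\in(1,2]$.
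\end{abstract}
\maketitle

\section{Introduction}
Let $\phi:\bR^d\to\bR$ be convex. Its graph is a hypersurface in $\bR^{d+1}$, with Fourier extension operator
\[\cE_\phi f(x,t):=\int_{\bR^d}e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\ddd\xi,\qquad (x,t)\in\bR^{d+1}.\]
The curvature of the graph is described by the Monge--Amp\`ere measure $\mu_\phi(E):=|\partial\phi(E)|$. The Hessian $D^2\phi$ exists almost everywhere, and $\det D^2\phi$ is the density of the absolutely continuous part of $\mu_\phi$. When the curvature degenerates, the natural substitute for the Stein--Tomas theorem \cite{Tomas,Stein} is the affine invariant inequality
\begin{equation}\label{E:affine}
\Big\|\cE_\phi\big((\det D^2\phi)^{\frac1{2(d+2)}}f\big)\Big\|_{L^{2+\frac4d}(\bR^{d+1})}\le C\|f\|_{L^2(\bR^d)}.
\end{equation}

For $d=1$, Sj\"olin \cite{Sjolin} proved \eqref{E:affine} with one constant for all convex curves. The corresponding question for convex hypersurfaces was studied by Carbery--Ziesler \cite{CZ}. For surfaces in $\bR^3$ there are results of Oberlin \cite{Oberlin}, Carbery--Kenig--Ziesler \cite{CKZ}, Palle \cite{Palle} and Li \cite{Li}; for hypersurfaces of revolution see Stovall \cite{Stovall17}. The closest earlier work is that of Lee--Oh \cite{LO}. They obtained the local form of \eqref{E:affine} for convex analytic $\phi$ of finite type when $d=2,3$, and a non-endpoint version when $d=4$. Their proof goes through the decay $|t|^{-d/2}$ of a damped oscillatory integral, and this decay can fail when $d\ge5$ \cite{CDMM}.

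For the fractional surface $\phi(\xi)=|\xi|^\alpha$, inequality \eqref{E:affine} goes back to Kenig--Ponce--Vega \cite{KPV}. It underlies the extremal theory of Di--Yan \cite{DY} and of Di--Liu--Yan \cite{DLY}. Building on Stovall's work on the paraboloid \cite{Stovall20}, the paper \cite{DLY} shows that the scale invariant $L^p\to L^q$ inequalities on this surface have extremals for $1\le p\le 2$. All these results in dimensions $d\geq2$ rely on the smoothness or on the special form of $\phi$.

\textbf{We show that, for a large class of convex surfaces in every dimension, these estimates depend only on the size of the curvature, and require neither smoothness nor Fourier decay.} To state the result, put
\[\delta(\xi,e):=\phi(\xi+e)-\phi(\xi)-\nabla\phi(\xi)\cdot e,\]
and let $B_R$ be the closed ball of radius $R$ about the origin.

\begin{definition}
Let $K\ge2$. A strictly convex $C^1$ function $\phi$ on $\bR^d$ is \emph{$K$-balanced} if
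\begin{equation}\label{E:balanced}
\delta(\xi,-e/K)\le\delta(\xi,e)\qquad\text{for all }\xi,e\in\bR^d.
\end{equation}
A function $W\ge0$, $W\not\equiv0$, is a \emph{$K$-regular weight} if, for every invertible affine map $T$ of $\bR^d$,
\[\|W\circ T\|_{C^{1/K}(B_2)}\le K\int_{B_1}W\circ T.\]
\end{definition}

Condition \eqref{E:balanced} is familiar from Caffarelli's theory \cite{Caffarelli91,GH,FM}. It holds whenever $\mu_\phi$ is a nonzero measure that is doubling on ellipsoids (Lemma \ref{L:MA}). If $P\neq0$ is a polynomial and $\beta>0$, then $|P|^\beta$ is a regular weight with $K=K(d,\deg P,\beta)$, because the polynomials of bounded degree form a finite dimensional, affine invariant space.

Consider exponents satisfying
\begin{equation}\label{E:admissible}
\frac2q+\frac dr=\frac d2,\qquad 2<q<\infty,\qquad r<\infty,\qquad \vartheta:=1-\frac2r,
\end{equation}
and the optimal constant
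\[M(\phi,W):=\sup_{\|f\|_{L^2}=1}\big\|\cE_\phi(W^{\vartheta/4}f)\big\|_{L^q_tL^r_x}.\]
Let $\mathbf S:=M(|\xi|^2/2,1)$ be the constant of the paraboloid. Our main result determines $M(\phi,W)$ up to a bounded factor.

\begin{thm}\label{T:main}
Let $d\ge1$, let $\phi$ be $K$-balanced and let $W$ be a $K$-regular weight. Let $\Gamma\in(0,\infty]$ be the least constant such that $W\le\Gamma\det D^2\phi$ almost everywhere. Then, under \eqref{E:admissible},
\[\mathbf S\,\Gamma^{\vartheta/4}\le M(\phi,W)\le C(d,K,q)\,\Gamma^{\vartheta/4}.\]
If $d\ge3$ and $W\equiv1$, the upper bound also holds at the endpoint $(q,r)=(2,\frac{2d}{d-2})$.
\end{thm}

\begin{cor}\label{C:affine}
Let $\phi:\bR^d\to\bR$ be convex, and suppose that
\[\Lambda^{-1}|P|^\beta\ddd\xi\le\mu_\phi\le\Lambda|P|^\beta\ddd\xi\]
for a polynomial $P\ne0$ and some $\beta>0$. Then \eqref{E:affine} holds with $C=C(d,\deg P,\beta,\Lambda)$.
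\end{cor}

The Gauss curvature measure of a closed convex hypersurface assigns to a set the area of the set of outer unit normals at its points.

\begin{cor}\label{C:closed}
Let $\Sigma$ be the boundary of a convex body in $\bR^{d+1}$. Suppose that its Gauss curvature measure is bounded above and below by positive multiples of its surface measure $\mathrm dS$. Then
\[\|\widehat{f\,\mathrm dS}\|_{L^{2+\frac4d}(\bR^{d+1})}\le C_\Sigma\|f\|_{L^2(\Sigma)}.\]
\end{cor}

Corollary \ref{C:affine} covers the fractional surfaces with $\alpha\geq2$ and all convex polynomials, but most of the functions it covers are far from smooth. Even for $P=1$, the Hessian may be unbounded and its eigenvalues may come arbitrarily close to zero \cite{Wang}. Fourier decay fails already for the mild example $\phi(\xi)=|\xi|^2+(|\xi|-1)_+^2$. If $\chi$ is a radial bump function concentrated near the unit sphere, then $\cE_\phi\chi(0,t)$ is the Fourier transform of a function with a corner. It decays like $|t|^{-2}$, which is slower than $|t|^{-d/2}$ when $d\ge5$.

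Our last result extends the precompactness theorem of \cite{DLY} to rough surfaces. The symmetries in it are the maps $f\mapsto\lambda^{-d/p}e^{-i(x_0\cdot\xi+t_0\phi(\xi))}f(\xi/\lambda)$, and an extremal sequence is a sequence of unit vectors along which the operator norm is approached.

\begin{thm}\label{T:extremal}
Let $\phi$ be balanced and positively homogeneous of degree $\alpha>2$, with $\det D^2\phi\ge c|\xi|^{d(\alpha-2)}$ almost everywhere for some $c>0$. Let $p\in(1,2]$ and $q=\frac{d+\alpha}dp'$. Then $\cE_\phi:L^p(\bR^d)\to L^q(\bR^{d+1})$ is bounded. Every extremal sequence has a subsequence that converges in $L^p$ after applying symmetries. In particular, extremals exist.
\end{thm}

\begin{rem}
We do not prove \eqref{E:affine} for arbitrary convex functions: both \eqref{E:balanced} and the regularity of the weight are used. Nor do we decide whether the critical inequality \eqref{E:affine} has extremals. The lower bound in Theorem \ref{T:main} is the analogue of the compactness threshold for that problem found in \cite{DY}.
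\end{rem}

The proof of Theorem \ref{T:main} starts from the $TT^*$ method. At times $|t|\sim1/H$ we cut the surface into caps of height $H$. Such caps were used for decay estimates in \cite{BNW}, and their geometry for rough $\phi$ comes from \cite{Caffarelli91,CG}. On each cap we smooth the multiplier at relative scale $2^{-k}$, in the spirit of the treatment of rough coefficients in \cite{Smith,Tataru}. The $k$-th piece satisfies the dispersive estimate only with a loss $2^{Ck}$, and this loss cannot be removed. The new observation is that the piece is pointwise smaller, by a factor $2^{-\varepsilon k}$, than a positive multiplier of the kind we are trying to estimate. By positivity, its norm is at most $C2^{-\varepsilon k}A$, where $A$ is the unknown best constant. Interpolating the two bounds gives $A\lesssim1+A^{1-\kappa}$ for some $\kappa>0$. Thus any H\"older regularity on caps suffices, in any dimension, and for the phase this regularity is supplied by convexity.

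Section \ref{S:pre} collects the geometry of balanced functions. Section \ref{S:L2} proves Theorem \ref{T:main} and its corollaries. Section \ref{S:Lp} proves Theorem \ref{T:extremal}.

As for notation, $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. Constants depend only on $d$, $K$ and the exponents, except in the proof of Corollary \ref{C:closed} and in Section \ref{S:Lp}, where they may depend on the surface. We write $\|F\|_{q,r}$ for the $L^q_tL^r_x$ norm and $\widehat F(t,\xi)$ for the Fourier transform in $x$. The adjoint of $\cE_\phi$ is
\[\cR F(\xi):=\int_\bR e^{-it\phi(\xi)}\widehat F(t,\xi)\ddd t.\]

\section{Preliminaries}\label{S:pre}
The material of this section is largely standard in the theory of the Monge--Amp\`ere equation; see \cite{CG,GH,FM,Gutierrez}. We prove it in the form needed below.

\subsection{Balanced functions}
The second derivative of $\phi$ along a line, parametrized by arclength, is a positive measure $\nu$ on that line. For a segment $I$, let $3I$ be the concentric segment of triple length.

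\begin{lem}\label{L:lines}
A strictly convex $C^1$ function is balanced if and only if
\begin{equation}\label{E:lines}
\nu(3I)\le C\nu(I)\qquad\text{for all segments }I,
\end{equation}
and the two constants control each other. In that case there are $1<\gamma_1<\gamma_2$, depending only on $K$, such that
\begin{equation}\label{E:growth}
\lambda^{\gamma_1}\delta(\xi,e)\le\delta(\xi,\lambda e)\le\lambda^{\gamma_2}\delta(\xi,e),\qquad\lambda\ge1.
\end{equation}
\end{lem}
\begin{proof}
We work on one line, with the base point at $0$. Put $\psi(s)=\delta(0,s)$, so that $\psi(s)=\int_0^s(s-y)\ddd\nu(y)$. If \eqref{E:balanced} holds, then for $s>0$
\[\tfrac s{2K}\,\nu\big([-\tfrac s{2K},0]\big)\le\psi(-s/K)\le\psi(s)\le s\,\nu([0,s]).\]
Hence prolonging a segment by the fraction $1/(2K)$ of its length, at either end, multiplies its measure by at most $1+2K$. Iteration gives \eqref{E:lines}.

Now assume \eqref{E:lines}. Looking at the middle third of $[0,s]$, we see that both $\psi(s)$ and $s\psi'(s)-\psi(s)=\int_0^sy\ddd\nu(y)$ are comparable to $s\nu([0,s])$. So $\gamma_1\le s\psi'/\psi\le\gamma_2$ with $\gamma_1>1$, which gives \eqref{E:growth}. Also $\psi(-s/K)\le\frac sK\nu([-s,0])\le\frac{C'}K\psi(s)$, which gives \eqref{E:balanced} for $K\geq C'$.
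\end{proof}

\begin{lem}\label{L:MA}
Let $\phi:\bR^d\to\bR$ be convex with $\mu_\phi\ne0$. Suppose that $\mu_\phi(2E)\le K_0\mu_\phi(E)$ for all ellipsoids $E$. Then $\phi$ is $K$-balanced with $K=K(d,K_0)$.
\end{lem}
\begin{proof}
For $v\in\partial\phi(\xi)$ put $\delta_v(\xi,e)=\phi(\xi+e)-\phi(\xi)-v\cdot e$. Suppose that the section $S=\{\xi+e:\delta_v(\xi,e)\le h\}$ is bounded. By John's theorem and an affine change of variables, we may assume $B_1\subset S\subset B_d$. The slopes of $\phi$ on $B_{1/2}$ differ from $v$ by at most $2h$, so $\mu_\phi(S)\lesssim\mu_\phi(B_{1/2})\lesssim h^d$. Alexandrov's maximum principle \cite[Chapter 1]{Gutierrez} gives
\[h^d\le C_d\,\mathrm{dist}(\xi,\partial S)\,\mu_\phi(S).\]
Thus $\mathrm{dist}(\xi,\partial S)\gtrsim1$, and $\xi+e\in S$ implies $\xi-e/K\in S$. If all the sections at $(\xi,v)$ are bounded, it follows that
\begin{equation}\label{E:subgradient}
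\delta_v(\xi,-e/K)\le\delta_v(\xi,e)\qquad\text{for all }e.
\end{equation}

The sections are bounded when $v$ is interior to the domain of the Legendre transform of $\phi$. This domain is convex, so its boundary is a null set. Every ball has positive $\mu_\phi$ measure, and hence contains a point with such a subgradient. Taking limits, we get \eqref{E:subgradient} at every point of differentiability. Since $\partial\phi(\xi)$ is the convex hull of the limits of nearby gradients, and \eqref{E:subgradient} is affine in $v$, it holds for all $\xi$ and all $v\in\partial\phi(\xi)$.

If $\partial\phi(\xi)$ were not a point, we could choose $e$ such that $v\cdot e$ is not constant on it, and $v$ maximizing $v\cdot e$. Then $\delta_v(\xi,se)=o(s)$ and $\delta_v(\xi,-se/K)\ge cs$ as $s\downarrow0$, contradicting \eqref{E:subgradient}. So $\phi\in C^1$. If $\phi$ were affine on a segment, \eqref{E:subgradient} would make it affine on the whole line. Then $\nabla\phi$ would take its values in a hyperplane, and $\mu_\phi=0$.
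\end{proof}

\subsection{Caps}
Let $\phi$ be $K$-balanced. For $\xi\in\bR^d$ and $h>0$, John's theorem and \eqref{E:balanced} provide an invertible linear map $L_{\xi,h}$ with
\[L_{\xi,h}B_1\subset\{e:\delta(\xi,e)\le h\}\subset L_{\xi,h}B_C.\]
We fix such maps and set
\[|e|_{\xi,h}:=|L_{\xi,h}^{-1}e|,\qquad\phi_{\xi,h}(z):=h^{-1}\delta(\xi,L_{\xi,h}z).\]
By \eqref{E:growth},
\begin{equation}\label{E:normalized}
c\min(|z|^{\gamma_1},|z|^{\gamma_2})\le\phi_{\xi,h}(z)\le\max(|z|^{\gamma_1},|z|^{\gamma_2}).
\end{equation}
By convexity, $|\nabla\phi_{\xi,h}|\le R^C$ on $B_R$ for $R\ge2$. This Lipschitz bound is all the regularity of the phase that we shall use.

\begin{lem}\label{L:compare}
If $R\ge2$ and $|\eta-\xi|_{\xi,h}\le R$, then
\begin{equation}\label{E:slow}
R^{-C}|e|_{\xi,h}\le|e|_{\eta,h}\le R^C|e|_{\xi,h}.
\end{equation}
If $h\le H$, then
\begin{equation}\label{E:scales}
(H/h)^{1/\gamma_2}|e|_{\xi,H}\lesssim|e|_{\xi,h}\lesssim(H/h)^{1/\gamma_1}|e|_{\xi,H}.
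\end{equation}
\end{lem}
\begin{proof}
Let $g=\phi_{\xi,h}$ and $|z|\le R$. The quantity $g(z+e)-g(z)-\nabla g(z)\cdot e$ is at most $R^C|e|$ for $|e|\le1$. For $|e|\ge2R$ it is at least $c(|e|-R)^{\gamma_1}-R^C|e|$. So the set where it is at most $1$ lies between two balls of radii $R^{\pm C'}$, which is \eqref{E:slow}. For \eqref{E:scales}, apply \eqref{E:normalized} to the set $\{\phi_{\xi,H}\le h/H\}$.
\end{proof}

For each $h$, choose a maximal family of points $\xi_\tau$, $\tau\in\cD_h$, such that the ellipsoids $\xi_\tau+L_\tau B_{c_0}$ are disjoint. Here $L_\tau:=L_{\xi_\tau,h}$, and we abbreviate $|\cdot|_\tau$ and $\phi_\tau$ in the same way. If $c_0$ is small, \eqref{E:slow} shows that the ellipsoids $\xi_\tau+L_\tau B_{1/2}$ cover $\bR^d$. Moreover,
\begin{equation}\label{E:overlap}
\#\{\tau\in\cD_h:|\xi-\xi_\tau|_\tau\le R\}\le R^C,\qquad\xi\in\bR^d,\quad R\ge2.
\end{equation}
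Indeed, by \eqref{E:slow} the corresponding disjoint ellipsoids lie in $\xi+L_{\xi,h}B_{R^C}$ and have volume at least $R^{-C}|\det L_{\xi,h}|$. Consequently there is a nonnegative smooth partition of unity $\{\chi_\tau\}_{\tau\in\cD_h}$, with $\chi_\tau$ supported in $\xi_\tau+L_\tau B_1$ and uniformly Lipschitz in the norm $|\cdot|_\tau$.

The next lemma says that few caps have nearly the same normal.

\begin{lem}\label{L:normals}
There is $m_0=m_0(d,K)$ such that, for all $h>0$ and $v\in\bR^d$,
\[\sum_{\tau\in\cD_h}\Big(1+h^{-1}\big|L_\tau^T(\nabla\phi(\xi_\tau)-v)\big|\Big)^{-m_0}\lesssim1.\]
\end{lem}
\begin{proof}
Since $\phi$ is superlinear, $v=\nabla\phi(\eta)$ for some $\eta$. Put $z=L_\tau^{-1}(\eta-\xi_\tau)$, so that $\nabla\phi_\tau(z)=h^{-1}L_\tau^T(v-\nabla\phi(\xi_\tau))$. If this vector has length at most $R$, where $R\geq2$, then
\[\phi_\tau(z)\le\nabla\phi_\tau(z)\cdot z\le R|z|.\]
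As $\gamma_1>1$, \eqref{E:normalized} forces $|z|\le R^C$. By \eqref{E:overlap}, this happens for at most $R^{C'}$ caps. It remains to sum over dyadic $R$.
\end{proof}

\section{The $L^2$ theory}\label{S:L2}
A change of variables, using $2/q=d\vartheta/2$, shows that $M(\phi,W)$ is unchanged under
\begin{equation}\label{E:invariance}
\phi(\xi)\ \mapsto\ h^{-1}\big(\phi(\xi_0+L\xi)-\ell(\xi)\big),\qquad W(\xi)\ \mapsto\ h^{-d}(\det L)^2\,W(\xi_0+L\xi),
\end{equation}
where $h>0$, $L$ is invertible and $\ell$ is affine. These maps preserve $K$ and $\Gamma$.

To prove the upper bound we may take $\Gamma=1$. It suffices to treat the normalized case
\[\phi(0)=0,\qquad\nabla\phi(0)=0,\qquad L_{0,1}=\mathrm{Id},\]
and to prove
\begin{equation}\label{E:goal}
\int|\cR F|^2\,\omega\ddd\xi\lesssim\|F\|_{q',r'}^2,\qquad\omega:=W^{\vartheta/2}(1+\phi)^{-N},
\end{equation}
for some $N=N(d,K)$. Indeed, applying \eqref{E:goal} to $\phi_{0,h}$ and scaling back gives the same bound with the weight $W^{\vartheta/2}(1+\delta(0,\cdot)/h)^{-N}$. Then we let $h\to\infty$ and use duality.

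\subsection{A family of amplitudes}
Let $\omega_h(\xi)$ be the maximum of $\omega$ on $\xi+L_{\xi,h}B_1$.

\begin{lem}\label{L:omega}
Let $H\le1$, $R\ge2$ and $\varepsilon_0=\vartheta/(2K)$. The function $z\mapsto\omega(\xi+L_{\xi,H}z)$ has $C^{\varepsilon_0}(B_R)$ norm $\lesssim_R\omega_H(\xi)$. Moreover, if $N$ is large enough,
\begin{equation}\label{E:knapp}
\omega_H(\xi)\lesssim\bigg(\frac{H^{d/2}}{|\det L_{\xi,H}|}\bigg)^{\vartheta},\qquad\omega_H(\xi)\lesssim(1+|\xi|)^{-d-1}.
\end{equation}
\end{lem}
\begin{proof}
Write $L=L_{\xi,H}$ and $E=\xi+LB_1$. We apply the regularity of $W$ to successive dilates of $E$. This shows that $W(\xi+Lz)^{\vartheta/2}$ has $C^{\varepsilon_0}(B_R)$ norm $\lesssim_R\max_EW^{\vartheta/2}$.

Next,
\[1+\phi(\xi+Lz)=1+\phi(\xi)+\ell(z)+H\phi_{\xi,H}(z)\]
with $\ell$ linear. The left side is positive, so $|\ell|\le2+\phi(\xi)$ on $B_1$. Hence this function and its gradient are $\lesssim_R1+\phi(\xi)$ on $B_R$. Exchanging the two points by means of \eqref{E:slow}, we see that the function is also $\gtrsim_R1+\phi(\xi)$ there. The H\"older bound follows.

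Since $W\le\det D^2\phi$ and $\nabla\phi_{\xi,H}$ is bounded on $B_1$,
\[\max_EW\lesssim\frac1{|E|}\int_EW\le\frac{|\nabla\phi(E)|}{|E|}\lesssim\frac{H^d}{(\det L)^2}.\]
This gives the first bound in \eqref{E:knapp}. Together with \eqref{E:scales}, what we have proved also gives
\[\omega_H(\xi)\lesssim\omega_1(\xi)\lesssim|\det L_{\xi,1}|^{-\vartheta}(1+\phi(\xi))^{-N}.\]
Here $|\det L_{\xi,1}|^{-1}\le(2+|\xi|)^C$ by \eqref{E:slow}, and $1+\phi(\xi)\gtrsim1+|\xi|$ by \eqref{E:normalized}. This proves the second bound.
\end{proof}

By Lemmas \ref{L:compare} and \ref{L:omega}, we have $\omega_h(\eta)\lesssim_R\omega_H(\xi)$ whenever $h\le H\le1$ and $|\eta-\xi|_{\xi,H}\le R$. For dyadic $h\le1$ define
\[\Omega_\tau:=\omega_h(\xi_\tau)\quad(\tau\in\cD_h),\qquad w_h:=\sum_{\tau\in\cD_h}\Omega_\tau\chi_\tau.\]
Then $\omega\le w_h\sim\omega_h$, and $w_h\sim\Omega_\tau$ on $\xi_\tau+L_\tau B_2$ for $\tau\in\cD_h$. The point of this family is that each member is H\"older continuous relative to every coarser member.

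\begin{lem}\label{L:holder}
There is $\varepsilon>0$ with the following property. If $h\le H\le1$ are dyadic and $\tau\in\cD_H$, then $z\mapsto w_h(\xi_\tau+L_\tau z)$ has $C^\varepsilon(B_2)$ norm $\lesssim\Omega_\tau$.
\end{lem}
\begin{proof}
Put $\rho=h/H$. Let $\xi,\xi'\in\xi_\tau+L_\tau B_2$ and $s=|\xi-\xi'|_\tau$. By Lemma \ref{L:compare}, $w_h(\xi)$ is an average of values $\omega(\eta)$ with $|\eta-\xi|_\tau\lesssim\rho^{1/\gamma_2}$. The same holds for $\xi'$. So Lemma \ref{L:omega} gives $w_h(\xi)\lesssim\Omega_\tau$ and
\[|w_h(\xi)-w_h(\xi')|\lesssim\big(s^{\varepsilon_0}+\rho^{\varepsilon_0/\gamma_2}\big)\Omega_\tau.\]
On the other hand, the Lipschitz bounds for the partition of unity at height $h$, together with \eqref{E:scales}, give
\[|w_h(\xi)-w_h(\xi')|\lesssim\rho^{-1}s\,\Omega_\tau.\]
We use the first bound if $s\ge\rho^2$ and the second otherwise. This proves the lemma with $\varepsilon=\varepsilon_0/(2\gamma_2)$.
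\end{proof}

Let $A_h$ be the least constant such that
\begin{equation}\label{E:Ah}
\int|\cR F|^2w_h\ddd\xi\le A_h\|F\|_{q',r'}^2
\end{equation}
for all $F$ supported in a time interval of length $1/h$. By \eqref{E:knapp}, the functions $w_h$ are bounded in $L^1\cap L^\infty$. Hence the Fourier multipliers $w_he^{it\phi}$ map $L^{r'}$ to $L^r$ uniformly in $h$ and $t$. In particular, each $A_h$ is finite. We shall prove that $A_h\lesssim1$. Since $\omega\le w_h$ for every $h$, this implies \eqref{E:goal}.

\subsection{Two estimates for each piece}\label{SubS:pieces}
For a function $m(t,\xi)$, put
\[\cB_m(F,G):=\iiint m(t_2-t_1,\xi)\,\widehat F(t_1,\xi)\,\overline{\widehat G(t_2,\xi)}\ddd\xi\ddd t_1\ddd t_2.\]
The left side of \eqref{E:Ah} is $\cB_m(F,F)$ with $m=w_he^{it\phi}$. Take an even function $\beta_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let $\beta(t)=\beta_0(t/2)-\beta_0(t)$. Then
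\begin{equation}\label{E:time}
\beta_0(t)+\sum_{h\le H\le1}\beta(Ht)=1\qquad\text{for }|t|\le1/h,
\end{equation}
where $H$ runs over dyadic numbers.

Fix $h\le H\le1$. For $\tau\in\cD_H$, use the coordinates $\xi=\xi_\tau+L_\tau z$. In them $\phi(\xi)=\ell_\tau(\xi)+H\phi_\tau(z)$, where $\ell_\tau$ is the tangent affine function at $\xi_\tau$. Define
\[b_\tau(\sigma,z):=\beta(\sigma)\,(\chi_\tau w_h)(\xi_\tau+L_\tau z)\,e^{i\sigma\phi_\tau(z)}.\]
By Lemma \ref{L:holder} and the Lipschitz bound for $\phi_\tau$, the functions $\partial_\sigma^jb_\tau$ with $j\le2$ have $C^\varepsilon$ norm $\lesssim\Omega_\tau$ in $z$.

Let $\varrho$ be a smooth function of integral one supported in $B_1$, and let $\varrho_k=2^{kd}\varrho(2^k\cdot)$. With convolution in $z$, put
\[b_{\tau,0}:=b_\tau*\varrho_0,\qquad b_{\tau,k}:=b_\tau*(\varrho_k-\varrho_{k-1})\quad(k\ge1).\]
These functions are supported where $\frac12\le|\sigma|\le2$ and $|z|\le2$, and they satisfy
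\begin{equation}\label{E:symbols}
|\partial_\sigma^jb_{\tau,k}|\lesssim2^{-\varepsilon k}\Omega_\tau\quad(j\le2),\qquad|\partial_z^\gamma b_{\tau,k}|\lesssim2^{m_0k}\Omega_\tau\quad(|\gamma|\le m_0).
\end{equation}
Here we take $m_0$ in Lemma \ref{L:normals} to be an integer. Finally, set
\[m_{\tau,k}(t,\xi):=e^{it\ell_\tau(\xi)}\,b_{\tau,k}\big(Ht,L_\tau^{-1}(\xi-\xi_\tau)\big),\qquad m_{H,k}:=\sum_{\tau\in\cD_H}m_{\tau,k},\qquad\cB_{H,k}:=\cB_{m_{H,k}}.\]
Then $\sum_{k\ge0}m_{H,k}=\beta(Ht)w_he^{it\phi}$ and $|m_{H,k}|\lesssim2^{-\varepsilon k}w_H$.

\begin{pro}\label{P:pieces}
Suppose that each of $F$ and $G$ is supported in a time interval of length $1/H$. Then
\begin{align}
|\cB_{H,k}(F,G)|&\lesssim2^{-\varepsilon k}A_H\,\|F\|_{q',r'}\|G\|_{q',r'},\label{E:gain}\\
|\cB_{H,k}(F,G)|&\lesssim2^{m_0k}H^{2/q}\,\|F\|_{1,r'}\|G\|_{1,r'}.\label{E:loss}
\end{align}
\end{pro}
\begin{proof}
For \eqref{E:gain}, we restore the original phase. Write $m_{H,k}(t,\xi)=e^{it\phi(\xi)}n(Ht,\xi)$, where
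\[n(\sigma,\xi)=\sum_\tau e^{-i\sigma\phi_\tau(z_\tau)}b_{\tau,k}(\sigma,z_\tau),\qquad z_\tau=L_\tau^{-1}(\xi-\xi_\tau).\]
The function $n$ is supported in $|\sigma|\le2$. By \eqref{E:symbols} and \eqref{E:overlap}, $|\partial_\sigma^jn|\lesssim2^{-\varepsilon k}w_H(\xi)$ for $j\le2$. Therefore
\[n(\sigma,\xi)=\int_\bR e^{i\lambda\sigma}n_\lambda(\xi)\ddd\lambda,\qquad|n_\lambda(\xi)|\lesssim\frac{2^{-\varepsilon k}}{1+\lambda^2}\,w_H(\xi).\]
It follows that
\[\cB_{H,k}(F,G)=\iint n_\lambda\,\cR(e^{-i\lambda Ht}F)\,\overline{\cR(e^{-i\lambda Ht}G)}\ddd\xi\ddd\lambda.\]
The Cauchy--Schwarz inequality in $\xi$ and the definition of $A_H$ give \eqref{E:gain}.

For \eqref{E:loss}, fix $t$ with $|t|\sim1/H$. It suffices to show that the Fourier multiplier $m_{H,k}(t,\cdot)$ maps $L^{r'}$ to $L^r$ with norm $\lesssim2^{m_0k}H^{2/q}$. Put $V_\tau=H^{d/2}/|\det L_\tau|$, so that $\Omega_\tau\lesssim V_\tau^\vartheta$ by \eqref{E:knapp}. Consider the analytic family
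\[m^{(\zeta)}:=\sum_\tau V_\tau^{\zeta-\vartheta}\,m_{\tau,k}(t,\cdot),\qquad0\le\operatorname{Re}\zeta\le1.\]
We sum over finitely many caps; the bounds will not depend on which ones.

If $\operatorname{Re}\zeta=0$, then $|m^{(\zeta)}|\lesssim1$ by \eqref{E:overlap}, so the multiplier is bounded on $L^2$. Integration by parts in $z$ bounds the convolution kernel of $m_{\tau,k}(t,\cdot)$ by
\begin{equation}\label{E:kernel}
C\,2^{m_0k}\,\Omega_\tau\,|\det L_\tau|\,\Big(1+\big|L_\tau^T(x+t\nabla\phi(\xi_\tau))\big|\Big)^{-m_0}.
\end{equation}
If $\operatorname{Re}\zeta=1$, we apply Lemma \ref{L:normals} with $v=-x/t$ and find that the kernel of $m^{(\zeta)}$ is $\lesssim2^{m_0k}H^{d/2}$. Stein's interpolation theorem at $\zeta=\vartheta$ finishes the proof, since $1/r=(1-\vartheta)/2$ and $d\vartheta/2=2/q$.
\end{proof}

\subsection{Closing the estimate}
To sum over time scales we use a dyadic inequality of a type that is common in refined Strichartz estimates; compare \cite{BV}.

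\begin{lem}\label{L:dyadic}
Let $1\le s<p<2$, and let $g\ge0$ be a function on $\bR$. Then, summing over all dyadic intervals,
\[\sum_I|I|^{2/p}\Big(\frac1{|I|}\int_Ig^s\Big)^{2/s}\lesssim\|g\|_{L^p}^2.\]
\end{lem}
\begin{proof}
Normalize $\|g\|_{L^p}=1$, and let $g^*=(\mathcal M g^s)^{1/s}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The $L^s$ average of $g$ on $I$ is at most $|I|^{-1/p}$, and at most $g^*(t)$ for each $t\in I$. So the sum is bounded by
\[\int_\bR\sum_{I\ni t}\min\big(|I|^{2/p-1}g^*(t)^2,\ |I|^{-1}\big)\ddd t\lesssim\int_\bR g^*(t)^p\ddd t\lesssim1.\qedhere\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main} under \eqref{E:admissible}}]
Fix a dyadic number $h_0\le1$, and let
\[A:=\max_{h_0\le h\le1}A_h<\infty.\]
Choose $\kappa\in(0,1)$ so small that $\varepsilon':=(1-\kappa)\varepsilon-\kappa m_0>0$, and define $s<q'$ by $1/s=1/q'+\kappa/q$.

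Let $h_0\le h\le1$, and let $F$ be bounded and compactly supported, with time support in an interval of length $1/h$. We insert \eqref{E:time} into the left side of \eqref{E:Ah}. The term with $\beta_0$ is
\[\lesssim\iint_{|t_1-t_2|\le1}\|F(t_1)\|_{L^{r'}}\|F(t_2)\|_{L^{r'}}\ddd t_1\ddd t_2\lesssim\|F\|_{q',r'}^2.\]
For the other terms, let $F_I$ be the restriction of $F$ to a dyadic time interval $I$ of length $1/H$. Complex interpolation between \eqref{E:gain} and \eqref{E:loss} gives
\[|\cB_{H,k}(F_I,F_{I'})|\lesssim2^{-\varepsilon'k}A^{1-\kappa}\,|I|^{-2\kappa/q}\,\|F_I\|_{s,r'}\|F_{I'}\|_{s,r'}.\]
For each $I$, the left side vanishes for all but $O(1)$ intervals $I'$. We sum over $k$, $I$, $I'$ and $H$, and apply Lemma \ref{L:dyadic} with $p=q'$ and $g(t)=\|F(t)\|_{L^{r'}}$. This gives
\[\sum_{H,k}|\cB_{H,k}(F,F)|\lesssim A^{1-\kappa}\sum_I|I|^{-2\kappa/q}\|F_I\|_{s,r'}^2\lesssim A^{1-\kappa}\|F\|_{q',r'}^2.\]
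We conclude that
\[A\le C(1+A^{1-\kappa}),\]
with $C$ independent of $h_0$. Since $A$ is finite, $A\lesssim1$. This proves \eqref{E:goal}, and hence the upper bound.

For the lower bound, let $\xi_0$ be a point where $W(\xi_0)>0$ and $\phi$ has a second order Taylor expansion, with Hessian $Q$. Apply \eqref{E:invariance} with $L=\lambda\,\mathrm{Id}$, $h=\lambda^2$ and the tangent affine function, and let $\lambda\to0$. The phases converge locally uniformly to $Q\xi\cdot\xi/2$, and the weights to the constant $W(\xi_0)$. Testing on compactly supported functions and using Fatou's lemma, we get
\[M\big(Q\xi\cdot\xi/2,\,W(\xi_0)\big)\le M(\phi,W).\]
If $\det Q>0$, the left side equals $\mathbf S\,(W(\xi_0)/\det Q)^{\vartheta/4}$ by \eqref{E:invariance}. If $\det Q=0$, a dilation along the kernel of $Q$ shows that it is infinite. Taking the essential supremum over $\xi_0$ finishes the proof.
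\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main} at the endpoint}]
Let $d\ge3$, $W\equiv1$, $\Gamma=1$ and $r_0=\frac{2d}{d-2}$. We repeat the construction of Subsection \ref{SubS:pieces} for all dyadic $H>0$, with $w_h$, $w_H$ and $\Omega_\tau$ replaced by $1$. Then $\sum_{H,k}m_{H,k}=e^{it\phi}$ for $t\ne0$, and \eqref{E:symbols} holds with $\varepsilon=1$. As in Lemma \ref{L:omega}, we have $|\det L_\tau|\lesssim H^{d/2}$.

Let each of $F$ and $G$ be supported in a time interval of length $1/H$. We claim that
\begin{equation}\label{E:KT}
|\cB_{H,k}(F,G)|\lesssim c_k\,H^{\frac d2(1-\frac1{r_1}-\frac1{r_2})-1}\,\|F\|_{2,r_1'}\|G\|_{2,r_2'}
\end{equation}
in the following two cases.
\begin{itemize}
\item For $2<r_1,r_2<r_0$ it holds with $c_k=2^{-k}$. This follows from the proof of \eqref{E:gain}, the non-endpoint estimates just established, and H\"older's inequality in time.
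\item For $r_1=r_2=\infty$ it holds with $c_k=2^{m_0k}$. This follows from \eqref{E:kernel} and Lemma \ref{L:normals}.
\end{itemize}
Interpolate with a small fixed weight on the second case. We obtain \eqref{E:KT} with $c_k=2^{-k/2}$ for all $(r_1,r_2)$ near $(r_0,r_0)$.

Now sum over $k$, and then over time intervals by the Cauchy--Schwarz inequality. The form $\cB_H:=\sum_k\cB_{H,k}$ satisfies \eqref{E:KT} with $c_k$ replaced by $1$, for all $(r_1,r_2)$ near $(r_0,r_0)$ and with no restriction on supports. This is the estimate of \cite[Lemma 4.1]{KT}. The bilinear interpolation argument in \cite[Section 6]{KT} deduces from it that
\[\sum_H|\cB_H(F,G)|\lesssim\|F\|_{2,r_0'}\|G\|_{2,r_0'},\]
which is the desired bound.
\end{proof}

\subsection{Some applications}
\begin{proof}[\textbf{Proof of Corollary \ref{C:affine}}]
The weight $W=|P|^\beta$ is regular, so $\mu_\phi$ is doubling on ellipsoids. By Lemma \ref{L:MA}, $\phi$ is balanced. Since $W\sim\det D^2\phi$ almost everywhere, the claim is Theorem \ref{T:main} with $q=r=2+4/d$ and $\vartheta=2/(d+2)$.
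\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C:closed}}]
Near each of its points, $\Sigma$ is the graph of a Lipschitz convex function $\phi$ whose Monge--Amp\`ere measure is comparable to Lebesgue measure. We use Caffarelli's localization theorem \cite{Caffarelli90}: if such a function on an open convex set agrees with a supporting affine function at more than one point, then the contact set has no extreme point in the open set. Every face of a convex body has an extreme point, so $\Sigma$ is strictly convex.

Small sections of $\phi$ are therefore compactly contained in its domain. The first paragraph of the proof of Lemma \ref{L:MA} applies to them and gives \eqref{E:subgradient} locally, for small $e$. As before, $\phi$ is $C^1$ and \eqref{E:lines} holds for short segments.

After rescaling a small neighbourhood of the point, we may assume that $\phi$ is $C^1$ and strictly convex on $B_{10}$, that $\det D^2\phi\gtrsim1$ there, and that \eqref{E:lines} holds whenever $3I\subset B_{10}$. Then $\nu(I)\lesssim1$ for all $I\subset B_{10}$. Iterating \eqref{E:lines}, we find an integer $m\ge1$ such that $\nu(I)\gtrsim|I|^m$ for all $I\subset B_2$.

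By compactness and Theorem \ref{T:main} with $W\equiv1$, it suffices to extend $\phi|_{B_1}$ to a balanced function $\Phi$ with $\det D^2\Phi\gtrsim1$. Take a smooth function $0\le\chi\le1$, supported in $B_3$ and equal to $1$ on $B_2$, and put
\[\Phi:=\chi^m\phi+C_1\Theta,\qquad\Theta(\xi):=(|\xi|^2-1)_+^{m+2}.\]
The terms of $D^2\Phi$ in which $\chi$ is differentiated are bounded and vanish on $B_2$. Outside $B_2$ we have $D^2\Theta\sim|\xi|^{2m+2}\,\mathrm{Id}$. So if $C_1$ is large, $\Phi$ is strictly convex and $\det D^2\Phi\gtrsim1$. On each line, its second derivative satisfies
\[\nu_\Phi\sim\chi^m\nu+\Theta''\ddd s.\]

We check \eqref{E:lines} for $\Phi$. If $|I|\ge1$, then $\nu_\Phi(I)\sim\int_I(1+|\xi|)^{2m+2}\ddd s$, and this quantity is doubling. Let $|I|\le1$. Considering the parts of $I$ inside and outside $B_2$, we get $\nu_\Phi(I)\gtrsim|I|^m$. Since $\sup_{3I}\chi^m\lesssim\inf_I\chi^m+|I|^m$,
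\[\int_{3I}\chi^m\ddd\nu\lesssim\int_I\chi^m\ddd\nu+|I|^m.\]
If $3I$ meets $B_1$, then $\Theta''\lesssim|I|^m$ on $3I$. Otherwise $\Theta''$ is a nonnegative polynomial of bounded degree on $3I$, and $\int_{3I}\Theta''\lesssim\int_I\Theta''$. Altogether $\nu_\Phi(3I)\lesssim\nu_\Phi(I)$, and $\Phi$ is balanced by Lemma \ref{L:lines}.
\end{proof}

\section{The $L^p$ convergence}\label{S:Lp}
In this section $\phi$, $p$ and $q$ are as in Theorem \ref{T:extremal}. The strategy of extracting profiles is that of \cite{Stovall20,DLY}. We carry it out for the adjoint operator, in the manner of \cite{Solimini}, which avoids both bilinear restriction estimates and truncation of the data. Put
\[n:=d+\alpha,\qquad s:=\tfrac{d+2}d\,p',\qquad\text{so that}\quad q'<s'<p\le2\le p'.\]
The group $\mathbb G$ of maps
\[gF(x,t)=\lambda^{n/q'}F\big(\lambda(x-x_0),\lambda^\alpha(t-t_0)\big)\]
acts isometrically on $L^{q'}(\bR^{d+1})$. Moreover,
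\begin{equation}\label{E:action}
\cR(gF)(\xi)=\lambda^{-d/p'}e^{-i(x_0\cdot\xi+t_0\phi(\xi))}\,\cR F(\xi/\lambda).
\end{equation}
Two sequences $g_l,g_l'\in\mathbb G$ are \emph{orthogonal} if $g_l^{-1}g_l'$ leaves every compact subset of $\mathbb G$. In that case $g_l^{-1}g_l'F\to0$ weakly and locally in measure for every $F\in L^{q'}$, as one sees by approximating $F$ with continuous functions of compact support.

\subsection{A refined estimate}
Let $\mathcal A_j=\{2^j\le|\xi|<2^{j+1}\}$. We apply Theorem \ref{T:main} with $W=|\xi|^{d(\alpha-2)}$ to functions supported in $\mathcal A_0$, interpolate with the trivial $L^1\to L^\infty$ bound, and rescale. This gives
\begin{equation}\label{E:annulus}
\|\cE_\phi(f1_{\mathcal A_j})\|_{L^s}\lesssim2^{-jn(1/s-1/q)}\|f\|_{L^p}.
\end{equation}
Fix a Schwartz function $\psi$ on $\bR^{d+1}$ whose Fourier transform equals $1$ on the graph of $\phi$ over $\mathcal A_0$. Define
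\[X(F):=\sup_{g\in\mathbb G}\Big|\int(g^{-1}F)(y)\,\psi(-y)\ddd y\Big|\lesssim\|F\|_{L^{q'}}.\]

\begin{lem}\label{L:refined}
We have $\|\cR F\|_{L^{p'}}\lesssim\|F\|_{L^{q'}}^{q'/s'}X(F)^{1-q'/s'}$. In particular, $\cE_\phi:L^p\to L^q$ is bounded. Moreover, $\cE_\phi:L^p\to L^s_{\mathrm{loc}}$ is compact.
\end{lem}
\begin{proof}
We follow Hedberg's argument \cite{Hedberg}. Let $\psi_j(x,t)=2^{jn}\psi(2^jx,2^{j\alpha}t)$, and let $\mathcal M$ be the maximal operator over boxes adapted to these dilations. Then
\[|\psi_j*F|\lesssim\min\big(\mathcal MF,\ 2^{jn/q'}X(F)\big),\]
and $\cR F=\cR(\psi_j*F)$ on $\mathcal A_j$. We use $s'\le p'$ and the dual form of \eqref{E:annulus}, and then sum two geometric series at each point:
\[\|\cR F\|_{L^{p'}}^{s'}\lesssim\int\sum_j2^{-jn(s'/q'-1)}|\psi_j*F|^{s'}\lesssim X(F)^{s'-q'}\int(\mathcal MF)^{q'}.\]
The maximal theorem gives the first claim.

For compactness, let $\|f\|_{L^p}\le1$. By \eqref{E:annulus}, the contribution of $|\xi|\geq R$ to $\cE_\phi f$ is uniformly small in $L^s$ when $R$ is large. The contribution of $|\xi|<R$ is bounded and Lipschitz, uniformly in $f$.
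\end{proof}

\subsection{Orthogonality of profiles}
The following inequality plays the role of the quasi-orthogonality in \cite[Lemma 4.3]{Stovall20}.

\begin{lem}\label{L:orthogonal}
Let $g_l^1,\dots,g_l^J$ be pairwise orthogonal sequences, and let $F^1,\dots,F^J\in L^{q'}$. Then
\[\limsup_{l\to\infty}\Big\|\sum_j\cR(g_l^jF^j)\Big\|_{L^{p'}}\le\Big(\sum_j\|\cR F^j\|_{L^{p'}}^p\Big)^{1/p}.\]
\end{lem}
\begin{proof}
By \eqref{E:action} and density, we may replace each $\cR F^j$ by a simple function with compact support in $\bR^d\setminus\{0\}$. Pass to a subsequence along which all ratios of dilation parameters converge in $[0,\infty]$, and group the indices whose scales are comparable. Different groups eventually have disjoint supports, and $p\le p'$, so it suffices to treat one group. Absorbing the limiting ratios into the profiles and rescaling, we may assume that all dilation parameters equal $1$.

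We are left with $\sum_je^{-iy_l^j\cdot(\xi,\phi(\xi))}b_j(\xi)$, where $|y_l^j-y_l^k|\to\infty$ for $j\ne k$. The functions $b_j$ are constant on each of finitely many disjoint bounded sets $E_i$, and vanish elsewhere. Consider the map sending $(b_j)$ to this sum, on the finite dimensional space of all such tuples. Its norm from $\ell^1(L^\infty)$ to $L^\infty$ is at most $1$. Its norm from $\ell^2(L^2)$ to $L^2$ is $1+o(1)$. Indeed, the cross terms are values of $\cE_\phi1_{E_i}$, and this function tends to zero at infinity because it is uniformly continuous and lies in $L^q$. By interpolation, the norm from $\ell^p(L^{p'})$ to $L^{p'}$ is at most $1+o(1)$.
\end{proof}

\subsection{Precompactness}
\begin{proof}[\textbf{Proof of Theorem \ref{T:extremal}}]
Let $M$ be the norm of $\cE_\phi:L^p\to L^q$, and let $\{f_l\}$ be an extremal sequence. Put
\[u_l:=\cE_\phi f_l,\qquad F_l:=\|u_l\|_{L^q}^{1-q}\,|u_l|^{q-2}u_l.\]
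Then $\|F_l\|_{L^{q'}}=1$ and $\int f_l\,\overline{\cR F_l}=\|u_l\|_{L^q}\to M$. Hence $\|\cR F_l\|_{L^{p'}}\to M$. Applying an element of $\mathbb G$ to $F_l$ amounts to applying a symmetry to $f_l$. So, by the compactness in Lemma \ref{L:refined}, every sequence $g_l^{-1}F_l$ has an almost everywhere convergent subsequence. We pass to subsequences freely.

Suppose that we have found pairwise orthogonal sequences $g_l^1,\dots,g_l^J$ such that $(g_l^j)^{-1}F_l\to F^j$ almost everywhere; initially $J=0$. Put
\[R_l^J:=F_l-\sum_{j\le J}g_l^jF^j,\qquad\eta_J:=\lim_{l\to\infty}\|\cR R_l^J\|_{L^{p'}}.\]
Then $(g_l^j)^{-1}R_l^J\rightharpoonup0$ for $j\le J$. The Br\'ezis--Lieb lemma \cite{BL}, applied $J$ times, gives
\begin{equation}\label{E:BL}
\lim_{l\to\infty}\|R_l^J\|_{L^{q'}}^{q'}=1-\sum_{j\le J}\|F^j\|_{L^{q'}}^{q'}.
\end{equation}
If $\eta_J=0$ we stop. Otherwise, Lemma \ref{L:refined} provides $g_l^{J+1}\in\mathbb G$ with
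\[\Big|\int\big((g_l^{J+1})^{-1}R_l^J\big)(y)\,\psi(-y)\ddd y\Big|\gtrsim\eta_J^{\,C}.\]
This sequence is orthogonal to the previous ones, since $(g_l^j)^{-1}R_l^J\rightharpoonup0$ for $j\le J$. Let $F^{J+1}$ be the almost everywhere limit of $(g_l^{J+1})^{-1}F_l$. It is also the weak limit of $(g_l^{J+1})^{-1}R_l^J$, so $\|F^{J+1}\|_{L^{q'}}\gtrsim\eta_J^{\,C}$. By \eqref{E:BL}, either the process stops or $\eta_J\to0$.

Lemma \ref{L:orthogonal} now gives
\[M\le M\Big(\sum_{j\le J}\|F^j\|_{L^{q'}}^p\Big)^{1/p}+\eta_J.\]
Therefore
\[\sum_j\|F^j\|_{L^{q'}}^p\ge1\ge\sum_j\|F^j\|_{L^{q'}}^{q'}.\]
As $p>q'$, there is exactly one profile $F$, and it has norm one. By \eqref{E:BL}, after applying symmetries we have $F_l\to F$ in $L^{q'}$. Thus
\[\int f_l\,\overline{\cR F}\to M=\|\cR F\|_{L^{p'}}.\]
Since $\|f_l\|_{L^p}=1$ and $L^p$ is uniformly convex, $\{f_l\}$ converges in $L^p$. Its limit is an extremal.
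\end{proof}

\end{document}
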